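\documentclass[a4paper,11pt]{article}
\usepackage{geometry,amsmath,amssymb,latexsym,enumerate}

\newtheorem{example}{Example}[section]
\newtheorem{Def}[example]{Definition}
\newtheorem{prop}[example]{Proposition}
\newtheorem{Theo}[example]{Theorem}
\newtheorem{cor}[example]{Corollary}
\newenvironment{prf}{\par\noindent{\bf Proof}\ }{\hfill$\Box$\par\medskip}

\def\Mod{\operatorname{Mod}}
\def\hMod{\widehat{\operatorname{Mod}}}
\def\Diff{\operatorname{Diff}}
\def\Homeo{\operatorname{Homeo}}
\def\Out{\operatorname{Out}}
\def\Hom{\operatorname{Hom}}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cM{\mathcal M}

\begin{document}

\title{\large\bf NIELSEN REALISATION FOR REDUCIBLE 3-MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

All 3-manifolds are connected and oriented. Actions of finite groups on closed manifolds are smooth and effective, but may reverse orientation. Let $M$ be a closed 3-manifold with fundamental group $\pi$ and mapping class group $\Mod(M)=\pi_0\Diff(M)$. An action of a finite group $G$ on $M$ induces a morphism $\phi\colon G\to\Mod(M)$, and we say that the action {\em realises} $\phi$. The Nielsen problem, solved for surfaces by Kerckhoff~\cite{Ke}, is to decide which $\phi$ can be realised.

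The lifts of an action to the universal cover form an extension $E$ of $\pi$ by $G$. Raymond and Scott~\cite{RS} showed that this extension need not exist, and Zimmermann~\cite{Z1} showed that for finite groups of mapping classes of a Haken manifold there is no other obstruction. The situation is quite different for a connected sum. Here $\pi$ has trivial centre, so that $E$ always exists, and yet realisation often fails. Further, $\Mod(M)\to\Out(\pi)$ may have a kernel, which contains the twists about 2-spheres. Chen and Tshishiku~\cite{CT} solved the problem for groups generated by such twists. The recent survey~\cite{Su} lists the reducible case as open even at the level of $\Out(\pi)$, and notes that among irreducible manifolds the literature does not cover the non-Haken Seifert manifolds with infinite fundamental group.

In this paper we deal with both cases. Our main results, Theorems 5.1 and 5.2, give necessary and sufficient conditions for realisation on any non-trivial connected sum, first in $\Out(\pi)$ and then in $\Mod(M)$. In outline, the conditions for $\Out(\pi)$ are that the normalisers in $E$ of the summand groups act on the universal covers of the summands, and that the characters of these actions extend to a class function which is a 4-dimensional real character on each finite subgroup of $E$. This class function has to satisfy two conditions on fixed subspaces, one of which bounds the number of ends of $E$ fixed by a finite subgroup (Definition 3.2).

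For $\Mod(M)$ we replace $\pi$ by the fundamental group of the frame bundle. This is part of a crossed module with cokernel $\Mod(M)$, and so $\phi$ has an obstruction class in a third cohomology group (section 1). If the class vanishes we obtain a double cover $\hat E$ of $E$, and the remaining conditions concern traces on spinors (Definition 3.3). The class can be non-zero for a group of order two whose outer action on $\pi$ is realised (Example 5.5).

The proof runs as follows. We show in section 2 that a mapping class is determined by its effect on frames and on the summands. The necessity of our conditions is deduced in section 3 from the equivariant sphere theorem. In section 4 we show that under these conditions a splitting of $E$ over finite groups can be rearranged so as to become the pattern of an equivariant connected sum.

The description of a given action as an equivariant connected sum is due to Meeks and Yau~\cite{MY1}. Graphs of groups were used to construct actions on handlebodies by McCullough, Miller and Zimmermann~\cite{MMZ}, and to study actions on sums of copies of $S^1\times S^2$ by Zimmermann~\cite{Z2}. Frames were used to detect sphere twists by Brendle, Broaddus and Putman~\cite{BBP}. What is added here is a criterion which involves no choice of splitting, and which controls the isotopy classes of the resulting diffeomorphisms.

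Section 6 shows that for non-Haken Seifert manifolds with infinite fundamental group the whole mapping class group is realised.

\section{Frames and crossed modules}

We use without comment the geometrisation theorem, and the theorem of Cerf and Hatcher~\cite{Ha} that $\Diff(Y)\to\Homeo(Y)$ is a weak equivalence for a compact 3-manifold $Y$. The degree of a homeomorphism $g$ is written $w(g)=\pm1$.

For a 3-manifold $Y$ without boundary, let $F(Y)$ be the space of open embeddings $\R^3\to Y$, modulo composition with $-1\colon\R^3\to\R^3$. This is a functor for all open embeddings. By \cite{Ki,Ha} it is weakly equivalent, for any smooth structure and metric, to the $SO(3)$-bundle of orthonormal frames modulo sign. Since $Y$ is parallelisable, $\pi_1F(Y)$ is a central extension of $\pi_1Y$ by a group of order two, whose generator is written $c$. Coverings of $F(Y)$ are taken at the level of fundamental groupoids, so that no local conditions are needed.

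A {\em spin map} of simply connected 3-manifolds is a homeomorphism together with one of its two lifts to the universal covers of the spaces $F$. The non-trivial spin map over the identity is again written $c$. In an action by spin maps of a group with a named central element $c$, this element is always required to act as $c$.

Suppose a finite group $\hat H$ acts by smooth spin maps and fixes a point $x$. The action on frames at $x$ is given by the rotations $w(h)\,dh_x$, and so the action on their double cover gives a morphism $\tau_x\colon\hat H\to SU(2)$, defined up to conjugacy. We write $s_x$ for its character.

\begin{prop} Let $\hat J$ be a spin map over the antipodal map $J$ of $S^3$, and $\hat g$ a spin map over $g\in O(4)$. Then the commutator of $\hat J$ and $\hat g$ is $1$ if $w(g)=1$, and is $c$ if $w(g)=-1$. If $g$ fixes $x$, then $s_{-x}(\hat g)=w(g)s_x(\hat g)$.
\end{prop}

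\begin{prf} The commutator defines a continuous morphism $O(4)\to\langle c\rangle$, and $s_{-x}(\hat g)=\pm s_x(\hat g)$ according as its value is $1$ or $c$. So it is enough to consider $r={\rm diag}(-1,-1,-1,1)$, which fixes the points of $F(S^3)$ over $\pm e_4$. Let $\gamma(t)=(\sin t,0,0,\cos t)$, and let $f(t)$ be the frame $(\gamma'(t),e_2,e_3)$. The loop $f(t)$, $-\pi\le t\le\pi$, is the orbit of a frame under a full rotation, and so represents $c$. Also $rf(t)=f(-t)$ in $F(S^3)$. Hence the lift of $r$ which is the identity over $e_4$ is $c$ over $-e_4$. Its traces at these points are $2$ and $-2$.
\end{prf}

Let $\hat H$ act by smooth spin maps on $X$ and $X'$, with the same $w$, and fixing $x$ and $x'$. Use rescaled exponential coordinates for invariant metrics near these points. In stereographic coordinates $J(\xi)=-\xi/|\xi|^2$. By an {\em equivariant connected sum} at $x,x'$ we mean the result of removing balls and identifying neighbourhoods of the unit spheres by $Ju$, where $u\colon T_xX\to T_{x'}X'$ is an equivariant orientation preserving isometry.

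\begin{cor} There is an equivariant connected sum at $x,x'$ whose gluing map lifts to an equivariant spin map if and only if $s_{x'}=ws_x$.
\end{cor}

\begin{prf} By Proposition 1.1, $\hat J\hat u$ is equivariant precisely when $\hat u$ conjugates $\tau_x$ to $w\tau_{x'}$. Two morphisms from a finite group to $SU(2)$ are conjugate if and only if they have the same character.
\end{prf}

Now let $Y$ be closed, with fundamental group $\pi$. Let $\hat D(Y)$ be the group of spin maps of the universal cover which normalise $\pi$. It is a covering group of $\Homeo(Y)$, with kernel the group $\hat\pi\cong\pi_1F(Y)$ of spin maps over deck transformations. Spin maps which cover homeomorphisms of closed manifolds are called {\em isotopic}, written $\simeq$, if they are joined by the lift of an isotopy. Let $\hMod(Y)$ be the group of isotopy classes in $\hat D(Y)$. Isotopic elements act by conjugation in the same way on $\hat\pi$. So we have a crossed module
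\[ \cM(Y)\colon\quad \mu\colon\hat\pi\to\hMod(Y). \]
Its cokernel is $\Mod(Y)$. Its kernel $Z(Y)$ is the image of $\pi_1\Homeo(Y)$ in $\pi_1F(Y)$, and is central in $\hat\pi$.

Let $\phi\colon G\to\Mod(Y)$ be a morphism. An {\em extension of type $\cM(Y)$ over $\phi$} is an exact sequence
\[ 1\to\hat\pi\to\hat E\to G\to1 \]
with a morphism $\sigma\colon\hat E\to\hMod(Y)$ which extends $\mu$, induces $\phi$, and is such that each $\hat e\in\hat E$ acts on $\hat\pi$ as $\sigma(\hat e)$ does. The obstruction theory for extensions of the type of a crossed module (Brown and Mucuk~\cite[Theorem 5.2]{BM}) gives the following.

\begin{prop} There is a class $k(\phi)\in H^3(G,Z(Y))$ which is zero if and only if an extension of type $\cM(Y)$ over $\phi$ exists. In that case the equivalence classes of such extensions correspond bijectively to $H^2(G,Z(Y))$.
\end{prop}

If an action realises $\phi$, then its inverse image in $\hat D(Y)$ is such an extension, and so $k(\phi)=0$.

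\section{Summands and sphere twists}

A closed 3-manifold is the union of a 3-sphere with holes $\Sigma$, of once punctured irreducible manifolds other than $S^3$ attached along spheres $S_1,\dots,S_r$, and of handles $S'_j\times[0,1]$, where each $S'_j$ is a 2-sphere. We call this a {\em standard decomposition}. The {\em twist} about a 2-sphere is the diffeomorphism of a collar given by the essential loop in $SO(3)$. We need the following known facts. For (a) and (b) see McCullough~\cite{Mc} and Hatcher and Wahl~\cite[\S2]{HW}.

\begin{enumerate}[(a)]
\item An orientation preserving mapping class which is trivial in $\Out(\pi)$ is a product of twists about the $S_i$ and $S'_j$. In particular it is trivial if the manifold is irreducible. These twists have order at most two, and the product of the twists about all the $S_i$ is trivial.
\item An automorphism of $\pi$ which restricts to a conjugation on the group of each irreducible summand is induced by a based orientation preserving diffeomorphism. Indeed it is a product of Fouxe-Rabinovitch generators which are realised by sliding summands and by sliding, reversing and permuting handles.
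\item If $Y$ is closed and irreducible, then each central element of $\pi_1Y$ is the trace of a loop of diffeomorphisms. For if the centre is non-trivial then $Y$ is a Seifert manifold \cite{CJ,Ga}, and one can use a loop of isometries.
\item If $c\in Z(Y)$, then the twist about the boundary of a ball $B\subset Y$ is isotopic to the identity relative to $B$. This is the exact sequence of the restriction map from diffeomorphisms of $Y$ to embeddings of $B$.
\end{enumerate}

\begin{prop} Let $Y$ be closed and irreducible. If $t\in\hat D(Y)$ preserves orientation and its underlying homeomorphism commutes with $\pi_1Y$, then $t\simeq1$ or $t\simeq c$.
\end{prop}

\begin{prf} By (a), $t$ is isotopic to a spin map over a deck transformation. This deck transformation is central, and (c) applies.
\end{prf}

From now until the end of section 5, $M$ is a closed 3-manifold which is not prime, with universal cover $X$ and fundamental group $\pi$. Thus $\pi$ has trivial centre and $Z(M)\subseteq\langle c\rangle$. A {\em factor} of $\pi$ is a conjugate of the group of an irreducible summand. A non-trivial finitely generated subgroup with at most one end lies in a unique factor, and each factor is its own normaliser in $\pi$. In particular automorphisms of $\pi$ permute the factors.

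Take any finite system of disjoint spheres cutting $M$ into punctured irreducible manifolds, with $S^3$ allowed. Its lift cuts $X$ into {\em blocks} $X_v^\circ$, indexed by the vertices of a tree. Filling the boundary spheres of a block with balls gives a manifold $X_v$, which is $S^3$ or $\R^3$. The factors are the non-trivial stabilisers of blocks. The next result recovers the summands without reference to the spheres.

\begin{prop} Let the factor $A$ be the stabiliser of the block $X_v^\circ$. Then the end compactification $M_A$ of $X/A$ is obtained from $X_v^\circ/A$ by attaching a ball to each boundary sphere, and $X/A\to M_A$ induces an isomorphism of fundamental groups.
\end{prop}

\begin{prf} The space $X/A$ is the union of $X_v^\circ/A$ and finitely many manifolds $U$, each a copy of one side of a lifted sphere in $X$. Each block is exhausted by 3-spheres with holes. Hence $U$ is an increasing union of balls with holes $U_n$, all with outer boundary $\partial U$. By Alexander's theorem $U_{n+1}$ arises by attaching a ball with holes to each inner boundary sphere of $U_n$. So we may embed the $U_n$ successively in the unit ball, with holes of diameter at most $1/n$. This identifies the ball with the end compactification of $U$. Both $U$ and the ball are simply connected.
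\end{prf}

Thus $X$ is an open subset of the universal cover $X_A$ of $M_A$. Let $f\colon X'\to X$ cover a homeomorphism $M'\to M$, and carry the factor $A$ to the factor $B$. Then $X'/A\to X/B$ extends over the ends, and so $f$ extends uniquely to a homeomorphism
\[ f_A\colon X'_A\to X_B, \]
its {\em cap} at $A$. Caps respect composition, and the cap of a spin map is a spin map. A lifted isotopy moves points a bounded distance, and so extends over the ends. Hence isotopic spin maps have isotopic caps. By the Alexander trick we also have the following.

\begin{enumerate}[(a)]\setcounter{enumi}{4}
\item Two spin maps $X'_A\to X_B$ which cover homeomorphisms $M'_A\to M_B$, and agree on a block stabilised by $A$, are isotopic.
\end{enumerate}

\begin{prop} Let $M'$ be a second closed non-prime manifold, and $\psi\colon\pi'\to\pi$ an isomorphism. Suppose given for each factor $A$ of $\pi'$ an orientation preserving $\psi$-equivariant homeomorphism $h_A\colon X'_A\to X_{\psi A}$.
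\begin{enumerate}[(i)]
\item There is an orientation preserving $\psi$-equivariant homeomorphism $\theta\colon X'\to X$.
\item Suppose $\psi$ is covered by an isomorphism $\hat\psi\colon\hat\pi'\to\hat\pi$, and that the $h_A$ are $\hat\psi$-equivariant spin maps with $h_{gAg^{-1}}\,\hat g_A\simeq(\hat\psi\hat g)_{\psi A}\,h_A$ for all $\hat g\in\hat\pi'$. Then $\theta$ can be chosen to be a $\hat\psi$-equivariant spin map with $\theta_A\simeq h_A$ for all $A$.
\item If $t\in\hat D(M)$ preserves orientation, commutes with $\hat\pi$, and has $t_A\simeq1$ for all factors $A$ of $\pi$, then $t$ is trivial in $\Mod(M)$.
\end{enumerate}
\end{prop}

\begin{prf} (i) The $h_A$ match the oriented irreducible summands of $M'$ with those of $M$. The numbers of handles agree, since they are the ranks of the quotients of $\pi'$ and $\pi$ by their factors. So there is an orientation preserving homeomorphism $M'\to M$ which induces $\psi$ on each factor, up to a conjugation. Now use (b).

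For the other parts, fix a standard decomposition of $M$ and a lift $\tilde\Sigma$ of $\Sigma$. Let $A_i$ stabilise the block which meets $\tilde\Sigma$ along a lift of $S_i$. Lift each twist to the spin map which is the identity on $\tilde\Sigma$, the collars being taken outside $\Sigma$. Away from the collars this lift is $1$ or $c$, and it changes from one to the other across each twisted collar. Hence the lift $t'_j$ of the twist about $S'_j$ acts on $\hat\pi$ by $\hat g\mapsto c^n\hat g$, where $n$ is the intersection number of $g$ with $S'_j$, and the lift $t_i$ of the twist about $S_i$ commutes with $\hat\pi$. By (e), the cap of $t_i$ at $A_i$ is isotopic to $c$, and all other caps of the $t_i$ and $t'_j$ at $A_1,\dots,A_r$ are isotopic to $1$.

(ii) Choose a spin map $\theta$ over the map given by (i). By Proposition 2.1, each $\theta_A$ is isotopic to $h_A$ or to $ch_A$. So the isomorphism $\hat\pi'\to\hat\pi$ induced by $\theta$ differs from $\hat\psi$ by a morphism to $\langle c\rangle$ which is trivial on all factors. We remove this difference by composing with some of the $t'_j$. We then compose with some of the $t_i$ to obtain $\theta_A\simeq h_A$ whenever $\psi A$ is one of the $A_i$. The same follows for their conjugates by equivariance.

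(iii) By (a), and since $\pi$ has trivial centre, $t$ is isotopic to a product of $c$, the $t_i$ and the $t'_j$, with exponents $0$ or $1$. No $t'_j$ occurs, since $t$ commutes with $\hat\pi$. So $t\simeq c^{\,n}\prod t_i^{n_i}$, and the hypothesis gives $c^{\,n+n_i}\in Z(M_{A_i})$. By the last statement of (a), $t$ has the same mapping class as $\prod t_i^{n+n_i}$. Each term of this product is trivial in $\Mod(M)$, by (d).
\end{prf}

\section{Local models}

Let $E$ be a group containing $\pi$ as a normal subgroup of finite index, and let $w\colon E\to\{\pm1\}$ be a morphism trivial on $\pi$. A {\em piece} of $E$ is a maximal member of the set of finitely generated subgroups with at most one end.

By a {\em splitting tree} we mean a tree $T$ on which $E$ acts cocompactly and without inversions, with finite edge stabilisers $E_e$, and with finitely generated vertex stabilisers $E_v$ having at most one end. Such a tree exists because $E$ is finitely presented (Dunwoody~\cite{D1}). We recall that a finitely generated subgroup with at most one end fixes a vertex. So the pieces are the maximal vertex stabilisers, and fall into finitely many conjugacy classes. Also the ends of $E$ correspond equivariantly to the ends of $T$ together with the vertices which have infinite stabiliser. We call the latter {\em infinite vertices}. Thus the ends of $E$ fixed by a finite subgroup $H$ correspond to the ends and the infinite vertices of the fixed subtree $T^H$.

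\begin{prop} The pieces which meet $\pi$ non-trivially are the normalisers $N_E(A)$ of the factors $A$. They include all the infinite pieces.
\end{prop}

\begin{prf} The group $N_E(A)$ meets $\pi$ in $A$, so contains $A$ with finite index and has at most one end. If a piece $P$ meets $\pi$ non-trivially, then $P\cap\pi$ lies in a unique factor $A$. So $P$ normalises $A$, and $P=N_E(A)$ by maximality. Applying this to a piece containing a given $N_E(A)$ proves the converse.
\end{prf}

Choose a set $\mathcal P$ of representatives of the conjugacy classes of pieces. Recall that smooth actions of finite groups on $S^3$ and on $\R^3$ are conjugate to orthogonal ones \cite{DL,MY2,KS}.

\begin{Def} {\em A {\it local model} for $(E,w)$ consists of a class function $\chi$ on the elements of finite order of $E$ and, for each $P\in\mathcal P$, a smooth, effective, proper and cocompact action of $P$ on an oriented manifold $X_P$ with orientation character $w$. For a finite subgroup $H$ put
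\[ d(H)=\frac1{|H|}\sum_{h\in H}\chi(h). \]
The following conditions are required.
\begin{enumerate}
\item[L1)] If $P$ is finite, then $X_P$ is the unit sphere of a 4-dimensional orthogonal representation with character $\chi|P$. If $P$ is infinite, then $X_P\cong\R^3$, and $\chi(g)=1+\operatorname{tr}dg_x$ whenever $g\in P$ fixes $x$.
\item[L2)] If $H\le K$ are finite and $d(H)=d(K)$, then every piece containing $H$ contains $K$.
\item[L3)] A finite subgroup $H$ fixes no end of $E$ if $d(H)=0$, and at most two ends if $d(H)=1$.
\end{enumerate}
The model is {\it adapted to $M$} if for each $P=N_E(A)$ in $\mathcal P$ there is an orientation preserving $A$-equivariant homeomorphism $X_P\to X_A$.}
\end{Def}

For a finite subgroup $H\le P$, the fixed set $X_P^H$ is a sphere or Euclidean space of dimension $d(H)-1$. It is empty if and only if $d(H)=0$.

Next let $(\hat E,\sigma)$ be an extension of type $\cM(M)$ over $\phi$, with $G$ finite. Put $E=\hat E/\langle c\rangle$, and let $w$ be given by the degrees of the classes $\phi(g)$. We write $\hat H$ for the inverse image of a subgroup $H$ of $E$.

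\begin{Def} {\em A {\it spin model} for $\hat E$ is a local model for $(E,w)$, with a lift of each action to an action of $\hat P$ on $X_P$ by spin maps, subject to the two conditions below. If $H$ is finite, and $g^{-1}Hg\le P\in\mathcal P$ fixes $x\in X_P$, we call the function $\hat h\mapsto s_x(\hat g^{-1}\hat h\hat g)$ on $\hat H$ a {\it spin character} of $H$, and say that it comes from the piece $gPg^{-1}$.
\begin{enumerate}
\item[L4)] Any two spin characters $s,s'$ of $H$ satisfy $s'=s$ or $s'=ws$.
\item[L5)] Let $d(H)=1$. Then the elements of infinite order in $N_E(H)$ fix the spin characters of $H$, and $s'=ws$ whenever $s,s'$ come from distinct infinite pieces.
\end{enumerate}
The spin model is {\it adapted to $M$} if for each $P=N_E(A)$ in $\mathcal P$ there is an orientation preserving $\hat A$-equivariant spin map $X_P\to X_A$ which conjugates each $\hat p\in\hat P$ to a map in the isotopy class $\sigma(\hat p)_A$.}
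\end{Def}

When $w=1$, conditions L4) and L5) just say that the trace of a rotation on spinors depends only on its conjugacy class in $\hat E$.

The last condition of the definition can also be simplified. Suppose the underlying local model is adapted. By Proposition 2.1, at least one of the two spin maps over $p\in N_E(A)$ lies in the class $\sigma(\hat p)_A$. If $c\notin Z(M_A)$ there is exactly one, so that the condition simply specifies the lift of the action. If $c\in Z(M_A)$ both do, and we ask only for $\hat A$-equivariance. The second case occurs precisely for lens spaces, by work of Hendriks and of Friedman and Witt (see \cite{CT}), but we shall not need this.

\begin{prop} An action of a finite group $G$ on $M$ gives an adapted spin model for the inverse image $\hat E$ of $G$ in $\hat D(M)$. In particular it gives an adapted local model for $(E,w)$.
\end{prop}

\begin{prf} By the equivariant sphere theorem \cite{MY1,D2} there is a $G$-invariant system of spheres cutting $M$ into punctured irreducible manifolds. Replace each sphere by the boundary of an invariant collar. Then $E$ acts without inversions on the tree $T$ of blocks. Since finite actions on $S^2$ are conjugate to orthogonal ones, the action of $\hat E$ extends to the disjoint union of the $X_v$. Each $E_v$ acts properly and cocompactly on $X_v$. It acts effectively, since $E$ acts on $X$ by isometries of some metric. So $T$ is a splitting tree. Choose round structures equivariantly on those $X_v$ which are spheres. For $P\in\mathcal P$ choose $v$ with $E_v=P$ and put $X_P=X_v$.

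Each edge $e$ at $v$ determines the centre $x_{e,v}$ of a ball in $X_v$, and the stabiliser of this point is $E_e$. If $e$ joins $v$ to $v'$, then $X_v$ and $X_{v'}$ are joined in $X$ by an equivariant connected sum at $x_{e,v}$ and $x_{e,v'}$. Let $g$ have finite order, and define $\chi(g)$ by the formulae of L1), using any vertex fixed by $g$. The two ends of a fixed edge give the same value, and $T^{\langle g\rangle}$ is connected. So $\chi$ is a well defined class function and L1) holds.

Let $H\le K$ and $d(H)=d(K)$. If $K$ fixes $v$ then $X_v^H=X_v^K$, and so $K$ fixes each edge at $v$ which is fixed by $H$. Since $T^H$ is connected and $T^K$ is non-empty, $T^H=T^K$. This proves L2).

If $d(H)=0$, then $T^H$ is a single vertex, which is not infinite. If $d(H)=1$, then $X_v^H$ is one point at an infinite vertex of $T^H$, and two antipodal points at any other vertex. So $T^H$ is a path, possibly unbounded, and its infinite vertices are extremities. This proves L3).

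By Corollary 1.2 the character $s_x$ of $\hat H$ is multiplied by $w$ on crossing an edge of $T^H$. It is constant on each component of $X_v^H$, and by Proposition 1.1 it is multiplied by $w$ on passing to an antipodal point. This proves L4). If $d(H)=1$, direct the path $T^H$. It follows that one character $s$ occurs at the initial end of every edge, and $ws$ at the final end. This gives the second part of L5). An element of $N_E(H)$ which fixes a vertex $v$ of $T^H$ preserves the finite set $X_v^H$, and so has finite order. Hence an element of infinite order translates the path, and fixes $s$.

Finally let $P=N_E(A)=E_v$. By Proposition 2.2 the identity of $X_v^\circ$ extends to an $\hat A$-equivariant spin map $X_v\to X_A$. It conjugates each $\hat p\in\hat P$ to a map which agrees with the cap $\hat p_A$ on the block. By (e) the model is adapted.
\end{prf}

\section{From local models to actions}

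Suppose given a local model for $(E,w)$. Let $T$ be a splitting tree all of whose vertex stabilisers are pieces. In each orbit choose a vertex whose stabiliser $P$ lies in $\mathcal P$, and form $E\times_PX_P$. This gives a family of manifolds $X_v$ permuted by $E$, which we orient so that each $g\in E$ has degree $w(g)$. For a spin model, $\hat E$ acts on the family by spin maps. The following is the main step in the construction.

\begin{prop} The tree $T$ can be chosen so that there is an $E$-equivariant injective assignment of a point $x_{e,v}\in X_v$ to each pair of an edge $e$ and an end point $v$ of $e$. For a spin model, we may further arrange that the characters $s,s'$ of $\hat E_e$ at the two points belonging to an edge $e$ satisfy $s'=ws$.
\end{prop}

\begin{prf} {\em Step 1: reduction.} Start with any splitting tree. If an edge $e$ has end points $v,v'$ in different orbits and $E_e=E_v$, collapse its orbit. After finitely many collapses there is no such edge, and we say $T$ is {\em reduced}.

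Then every $E_v$ is a piece. For suppose $E_v\le E_u$ with $u\ne v$. The group $E_v$ fixes the path from $v$ to $u$, and so is finite. Since $T$ is reduced, the next vertex of the path is in the orbit of $v$, and so has stabiliser exactly $E_v$. Continuing in this way gives $E_u=E_v$.

Let $H=E_v\cap E_{v'}$ be the stabiliser of an edge. By L2),
\[ d(K)<d(H)\quad\mbox{for every finite group $K$ properly containing $H$.}\tag{$*$} \]
Also $d(H)\ge1$. For otherwise $E_v$ and $E_{v'}$ are finite, and equal to $H$ by $(*)$. Then $v'=gv$ for some $g$, which normalises $H$. Since $g$ moves a vertex through an odd distance and there are no inversions, $g$ is a translation along an axis. This axis lies in the $g$-invariant subtree $T^H$, contrary to L3).

If $d(H)\ge2$, then $X_v^H$ has positive dimension, and by $(*)$ its points with larger stabiliser lie in countably many submanifolds of smaller dimension. So there are uncountably many points with stabiliser $H$, and we can choose the required points for these edges one orbit at a time. Further, an element of $H$ which reverses orientation fixes a tangent vector, and so is a reflection. It acts on frames by a half turn, whose lifts have trace zero. So $s=ws$, and the condition on characters follows from L4).

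{\em Step 2: the edges with $d(H)=1$.} Let $H$ be the stabiliser of such an edge. By $(*)$ and Step 1, every edge of $T^H$ has stabiliser exactly $H$, and so does every point of $X_v^H$ for $v\in T^H$. Hence $W=N_E(H)/H$ acts freely on the edges of $T^H$, with finitely many orbits. Each vertex stabiliser $W_v$ acts freely on $X_v^H$. So $W_v$ has order at most two, and is trivial if $v$ is infinite. In particular $T^H$ is locally finite.

We construct a path $L_H$ with the same vertices as $T^H$, on which $W$ acts without inversions and freely on edges, and whose infinite vertices are extremities.

If $W$ is finite, then $T^H$ is finite and $W$ fixes a vertex, so that $|W|\le2$. By L3) there are at most two infinite vertices. If $W=1$, list the vertices in any order which has the infinite ones at the extremities. If $|W|=2$, the fixed vertex is unique and not infinite. Place it in the middle, and list representatives of the other orbits on one side, with the infinite one, if any, last. Place their images on the other side.

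If $W$ is infinite, then it is finitely generated and fixes no vertex, and so contains a translation. By L3), $T^H$ has exactly two ends and no infinite vertices. The line joining the ends is $W$-invariant. An involution in $W$ fixes just one vertex, and this lies on the line. So the vertices off the line form finitely many free orbits. Insert representatives of these orbits into one edge of the line, and extend equivariantly.

Do this for one $H$ in each conjugacy class, and translate by $E$. The subtrees $T^H$ for different $H$ have no edges in common. Replacing a subtree of a tree by another tree on the same vertices gives a tree. The same holds if we replace all the $T^H$ by the $L_H$ at once, since the result is connected and a circuit would involve only finitely many of them. We obtain a splitting tree with the same vertex stabilisers, in which the edges treated in Step 1 are unchanged.

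{\em Step 3: the points for the edges of $L_H$.} The edges of $L_H$ at $v$ form a free $W_v$-set with no more elements than the free $W_v$-set $X_v^H$. So there is an equivariant injection from the first to the second. Choosing one for each $W$-orbit of vertices gives the required points. This finishes the proof, except for a spin model in which the spin characters of $H$ satisfy $s\ne ws$.

In that case direct $L_H$. By L4) and Proposition 1.1, at a vertex which is not infinite one point of $X_v^H$ has character $s$ and the other has $ws$. By L5) we can name the two characters so that an infinite first vertex has character $s$ and an infinite last vertex has $ws$. Assign to each edge the point with character $s$ at its initial vertex, and the point with character $ws$ at its final vertex.

An element of $N_E(H)$ which preserves the direction lies in $H$ or has infinite order, and so fixes $s$, by L5). An element which reverses the direction fixes a vertex $v$ and exchanges the two points of $X_v^H$, and so exchanges $s$ and $ws$. Hence the assignment is $N_E(H)$-equivariant, and extends to the conjugates of $H$.
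\end{prf}

\begin{prop} An adapted local model gives a closed 3-manifold $M'$ with fundamental group $\pi$, and an action of $E/\pi$ on $M'$ whose group of lifts to the universal cover $X'$ is $E$, with orientation character $w$. For each $P=N_E(A)$ in $\mathcal P$, there is a block of $X'$ which is $P$-equivariantly identified with the complement of a family of balls in $X_P$. For a spin model the same holds with $\hat E$ and $\hat P$ acting by spin maps.
\end{prop}

\begin{prf} Take the tree and points of Proposition 4.1, and an $E$-invariant metric on the union of the $X_v$. The points fall into finitely many orbits, and so have disjoint balls of some fixed radius about them. For an edge $e$, the representations of $E_e$ on the tangent spaces at its two points both have character $\chi-1$. So there is an equivariant isometry $u$ between them, and on replacing $u$ by $-u$ if necessary we may assume it preserves orientation. For a spin model we choose $u$, and a lift of the gluing map, by Corollary 1.2. Make these choices for one edge in each orbit, translate them, and form all the connected sums.

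The result $X'$ is oriented, and is simply connected because $T$ is a tree. The action of $E$ is smooth, effective, proper and cocompact. For a spin model the double covers of the frame bundles are glued together equivariantly, so that $\hat E$ acts by spin maps. By Proposition 3.1 each group $\pi\cap E_v$ is trivial or a factor, and so acts freely on $X_v$, since the model is adapted. Hence $\pi$ acts freely on $X'$, and we put $M'=X'/\pi$. The gluing spheres cut $M'$ into punctured copies of the irreducible manifolds $X_v/(\pi\cap E_v)$.
\end{prf}

\section{The realisation theorems}

A mapping class has an outer action and a degree, and these give a morphism $\Mod(M)\to\Out(\pi)\times\{\pm1\}$. Since $\pi$ has trivial centre, a morphism $\omega\colon G\to\Out(\pi)\times\{\pm1\}$ determines a unique extension $E$ of $\pi$ by $G$, together with a morphism $w\colon E\to\{\pm1\}$.

\begin{Theo} Let $M$ be a closed oriented 3-manifold which is not prime, and let $G$ be a finite group. Let $\omega\colon G\to\Out(\pi)\times\{\pm1\}$ be a morphism with values in the image of $\Mod(M)$. Then $\omega$ is induced by an action of $G$ on $M$ if and only if $(E,w)$ has a local model adapted to $M$.
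\end{Theo}

\begin{prf} Necessity is part of Proposition 3.4. Conversely, let $M'$ be given by Proposition 4.2. For $P=N_E(A)$ in $\mathcal P$, restrict the given map $X_P\to X_A$ to the block of $X'$ contained in $X_P$. By Proposition 2.2 this extends to an orientation preserving $A$-equivariant homeomorphism $h_A\colon X'_A\to X_A$.

Every other factor has the form $B=eAe^{-1}$ for such an $A$ and some $e\in E$. By hypothesis there is a homeomorphism $f$ of $X$, of degree $w(e)$, which normalises $\pi$ and acts on it as $e$ does. Put $h_B=f_A\,h_A\,(e_A)^{-1}$. This is $B$-equivariant and preserves orientation. Proposition 2.3(i) now gives a homeomorphism $M'\to M$ inducing the identity of $\pi$. It is isotopic to a diffeomorphism, which we use to transport the action.
\end{prf}

\begin{Theo} Let $M$ be a closed oriented 3-manifold which is not prime, let $G$ be a finite group, and let $\phi\colon G\to\Mod(M)$ be a morphism. Then $\phi$ is realised by an action if and only if the class
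\[ k(\phi)\in H^3(G,Z(M)) \]
is zero and one of the finitely many extensions of type $\cM(M)$ over $\phi$ has a spin model adapted to $M$.
\end{Theo}

\begin{prf} Necessity follows from Propositions 1.3 and 3.4. Conversely, let $(\hat E,\sigma)$ have an adapted spin model, and let $\hat E$ act on $X'$ as in Proposition 4.2. This identifies $\hat\pi$ with the group of spin maps over deck transformations of $X'$. For $P=N_E(A)$ in $\mathcal P$ we obtain, as in the last proof, an orientation preserving $\hat A$-equivariant spin map $h_A\colon X'_A\to X_A$. Since the model is adapted, (e) gives
\[ h_A\,\hat p_A\simeq\sigma(\hat p)_A\,h_A\qquad(\hat p\in\hat P). \]
It follows that for $B=eAe^{-1}$ the isotopy class of
\[ h_B=\sigma(\hat e)_A\,h_A\,(\hat e_A)^{-1} \]
is independent of the choice of $\hat e$. This map preserves orientation, and it is $\hat B$-equivariant because $\hat e$ and $\sigma(\hat e)$ act in the same way on $\hat\pi$. By construction
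\[ h_{eBe^{-1}}\,\hat e_B\simeq\sigma(\hat e)_B\,h_B\tag{$**$} \]
for all factors $B$ and all $\hat e\in\hat E$.

For $\hat e\in\hat\pi$, formula $(**)$ is the hypothesis of Proposition 2.3(ii). So there is an orientation preserving $\hat\pi$-equivariant spin map $\theta\colon X'\to X$ with $\theta_B\simeq h_B$ for all $B$. After an isotopy we may assume $\theta$ is a diffeomorphism. Let $\hat e\in\hat E$, and let $f$ represent $\sigma(\hat e)$. Then $t=f^{-1}\theta\hat e\theta^{-1}$ preserves orientation and commutes with $\hat\pi$, and by $(**)$ all its caps are isotopic to $1$. By Proposition 2.3(iii), $t$ is trivial in $\Mod(M)$. So $\theta$ carries the action of $G$ on $M'$ to an action which realises $\phi$.
\end{prf}

The only data in these theorems which are not algebraic are the actions of the infinite pieces. They concern one aspherical summand at a time, and for Haken summands are the subject of \cite{Z1}. If no summand is aspherical, then a model is a choice among finitely many representations of finite groups.

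We make the conditions explicit in two cases for the connected sum $M_n$ of $n\ge2$ copies of $S^1\times S^2$. Here $\pi=F_n$ is free and has no factors, so that every model is adapted. Splitting trees are locally finite, and a finite subgroup of $E$ fixes an end if and only if its centraliser is infinite.

\begin{cor} Let $G$ be a finite cyclic subgroup of $\Out(F_n)$, and let $T$ be any reduced splitting tree for $E$. Then $G$ is induced by an orientation preserving action on $M_n$ if and only if at each vertex of $T$ at most two non-trivial groups occur as stabilisers of edges, and, if two occur, their orders are coprime.
\end{cor}

\begin{prf} Finite subgroups of $E$ embed in $G$, and so are cyclic. In a local model $E_v$ therefore acts on $S^3\subset\mathbb C^2$ by two characters, and the non-trivial stabilisers of points are among the two kernels, which meet trivially. By Step 1 of Proposition 4.1, each edge stabiliser at $v$ is the stabiliser of a point. This proves necessity.

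Conversely, identify $G$ with a group of roots of unity. Let $E_v$ have order $m$, and let the non-trivial edge stabilisers at $v$ be those among the subgroups of coprime orders $a,b$, where $a$ or $b$ may be $1$. Since units modulo $b$ lift to units modulo $m/a$, and similarly with $a,b$ exchanged, there are integers $k,l$ with
\[ (k,m)=a,\quad k\equiv1\bmod b,\qquad (l,m)=b,\quad l\equiv1\bmod a. \]
Let $z\in E_v$ act by ${\rm diag}(z^k,z^l)$, using the same $k,l$ throughout an orbit of vertices. The action is effective. Its real character on any edge stabiliser is $2+z+\bar z$, so these characters define a class function $\chi$. The edge stabilisers are stabilisers of points, so L2) follows as in Proposition 3.4. A subgroup with $d=0$ fixes no edge, and $d=1$ does not occur, so L3) holds.
\end{prf}

\begin{cor} Let $\phi$ be the inclusion of an orientation preserving subgroup of order two in $\Mod(M_n)$. Then $\phi$ is realised if and only if there is an extension $\hat E$ of type $\cM(M_n)$ over $\phi$ in which $c$ is the only involution with infinite centraliser.
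\end{cor}

\begin{prf} The pieces have order at most two. An involution in $SO(4)$ is either a half turn, which has $d=2$ and lifts of order four and trace zero, or the antipodal map, which has $d=0$ and lifts of order two. So $\hat E$ dictates which of these must be used for each piece, and the resulting action lifts to $\hat P$. Conditions L1), L2), L4) and L5) then hold. Condition L3) says that the involutions of $E$ whose lifts have order two have finite centraliser.
\end{prf}

\begin{example} {\em Let $E$ be free of rank two, let $\pi=F_3$ be a subgroup of index two, and let $G=E/\pi$. By Theorem 5.1 the outer action of $G$ is induced by an orientation preserving involution of $M_3$. By Proposition 2.3, or by \cite{BBP}, the orientation preserving mapping classes form the group
\[ \Out(\pi\times\langle c\rangle)=\Hom(\pi,\Z/2)\rtimes\Out(\pi). \]
So the lifts $\phi$ of the outer action to this group are classified, up to conjugation by twists, by $H^1(G,\Hom(\pi,\Z/2))$. Since $E$ and $\pi$ are free, the spectral sequence of the extension identifies this group with $H^3(G,\Z/2)=\Z/2$. There are thus two classes of lifts. But every central extension of $E$ splits, so that only the trivial class admits an extension $\hat E$. For the other class $k(\phi)\ne0$, and we have a mapping class of order two which contains no involution.}
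\end{example}

\section{Non-Haken Seifert manifolds}

We now turn to the irreducible case left in \cite{Su}, where there turns out to be no obstruction.

\begin{Theo} Let $M$ be a closed, oriented, irreducible Seifert manifold which is not Haken and has infinite fundamental group. Then $\Diff(M)\to\Mod(M)$ has a section.
\end{Theo}

\begin{prf} The base orbifold $B$ is a Euclidean or hyperbolic 2-sphere with three cone points $x_1,x_2,x_3$, and the Euler number is non-zero \cite{Sc1}. The fibre generates the centre of $\pi$, and the quotient is the triangle group $\Delta$ of $B$. An automorphism of $\pi$ which induces the identity of $\Delta$ fixes the fibre, since the extension class in $H^2(\Delta,\Z)$ has infinite order. It is then the identity, since $\Hom(\Delta,\Z)=0$. Homotopic diffeomorphisms of $M$ are isotopic \cite{Sc2,BO}. Hence $G=\Mod(M)$ embeds in $\Out(\Delta)$.

Identify $B$ with the Riemann sphere so that the $x_i$ are the cube roots of unity. Automorphisms of $\Delta$ are induced by homeomorphisms of $B$ \cite{ZVC}, and the isotopy class of such a homeomorphism is determined by its degree and its permutation of the $x_i$. Both of these can be read from the outer automorphism. So $\Out(\Delta)$ is the group of conformal and anticonformal symmetries of the orbifold $B$. In this way $G$ acts on $B$, preserving the set $\{0,\infty\}$.

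Now $M$ is the circle bundle of an orbifold line bundle ${\mathcal O}(D)$, where $D=\sum r_x\,x$ is a rational divisor and the denominator of $r_x$ divides the order of the point $x$. The bundle is determined topologically by $\deg D$ and the residues of the $r_{x_i}$ modulo $1$ \cite{FS}. An element $g\in G$ comes from an automorphism of $\pi$, and so preserves the extension class up to sign. Since $\deg D\ne0$, this sign is the degree of $g$ on $B$. Hence $D$ and $gD$ give isomorphic bundles, and the residues are constant on $G$-orbits. So there is a $G$-invariant divisor with the correct residues, and its degree differs from $\deg D$ by an integer.

There is also a $G$-invariant integral divisor of degree one, namely
\[ [x_1]+[x_2]+[x_3]-[0]-[\infty]. \]
Adding a multiple of this, we may assume that $D$ itself is $G$-invariant. Then $G$ acts on ${\mathcal O}(D)$, by sending a local meromorphic function $f$ to $f\circ g^{-1}$ if $g$ is conformal, and to its complex conjugate otherwise. This gives a smooth action on the circle bundle $M$ which covers the action on $B$. Since $\Mod(M)$ embeds in $\Out(\Delta)$, the diffeomorphism assigned to $g$ lies in the class $g$.
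\end{prf}

\end{document}
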